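\documentclass[11pt,reqno]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb,fullpage}

\newtheorem{theirtheorem}{Theorem}
\renewcommand{\thetheirtheorem}{\Alph{theirtheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Sets of Integers with Doubling Less than Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A\subseteq\Z$ be a set of $k$ elements with $|A+A|=3k-3+r$, where $0\le r\le k-5$. We show that at least one of the following holds:

(a) $A$ is contained in an arithmetic progression with at most $2k-1+2r$ terms;

(b) $A$ is contained in a Freiman isomorphic copy of the set of lattice points of a convex polygon, and this set has at most $k+r$ elements.

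\noindent Both bounds and the range of $r$ are best possible. This proves Freiman's $3k-3+b$ conjecture for every $k\ge 11$, and his conjectured formula for the largest volume of a set of integers whenever $|A+A|\le 4k-8$.

We also give a version for distinct summands, which continues the theorem of Lev and Smeliansky, and a version for sets of any dimension. The proof uses generic linear sections of toric varieties.
\end{abstract}

\section{Introduction}

For finite subsets $A$ and $B$ of an abelian group, we write $A+B=\{a+b\mid a\in A,\,b\in B\}$. A map $\psi$ from $A$ to an abelian group is a \emph{Freiman homomorphism} if $a_1+a_2=a_3+a_4$ implies $\psi(a_1)+\psi(a_2)=\psi(a_3)+\psi(a_4)$. It is a \emph{Freiman isomorphism} onto its image if the converse also holds. For $A$ in a torsion-free group, the \emph{dimension} $\dim A$ is the largest $d$ such that $A$ is Freiman isomorphic to a subset of $\Z^d$ lying in no hyperplane. The \emph{volume} $\vol(A)$ is the least number of lattice points in the convex hull of such a subset. In particular, a one-dimensional set $A\subseteq\Z$ with $\min A=0$ and $\gcd(A)=1$ has volume $\max A+1$.

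Freiman's Theorem bounds the dimension of $A$, and the ratio $\vol(A)/|A|$, in terms of $|A+A|/|A|$. The exact form of this dependence is known only for very small sumsets. The model result is Freiman's $3k-4$ Theorem \cite{F1}, which Lev and Smeliansky \cite{LS} extended to distinct sets.

\begin{theirtheorem}\label{thmA}
Let $A,B\subseteq\Z$ be finite, with $\min A=\min B=0$, $\max A\ge\max B$ and $\gcd(A)=1$. If $|A+B|\le|A|+2|B|-4$, then $\max A\le |A+B|-|B|$.
\end{theirtheorem}

Two-dimensional sets appear once $|A+A|\ge 3|A|-3$. They are described by the planar case of Freiman's $2^d$--Theorem. The following form, with exact constants, is the case $A=B$ of a theorem of Grynkiewicz and Serra \cite[Theorem 1.1(i)]{GS}.

\begin{theirtheorem}\label{thmB}
Let $s\ge2$ be an integer and let $A\subseteq\R^2$ be finite, with $2|A|\ge4s^2-6s+3$. If $|A+A|<(4-\frac2s)|A|-2s+1$, then $A$ is covered by $s-1$ parallel lines.
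\end{theirtheorem}

Much less has been known about one-dimensional sets in the same range. Call $I\cup J$ a \emph{bi-arithmetic progression} if $I$ and $J$ are arithmetic progressions with a common difference and $I+I$, $I+J$, $J+J$ are pairwise disjoint. Freiman's $3k-3+b$ conjecture (see \cite{Jin,JM}) concerns large sets $A\subseteq\Z$ with $|A|=k$ and
$$3k-3\le|A+A|=3k-3+r<\tfrac{10}{3}k-5.$$
It asserts that $A$ lies either in an arithmetic progression with at most $2k-1+2r$ terms or in a bi-arithmetic progression with at most $k+r$ terms. Freiman \cite{F1} settled the case $r=0$. Jin \cite{Jin} used nonstandard analysis to prove the conjecture for $r\le\epsilon k$, where $\epsilon>0$ is a small unspecified constant.

Freiman \cite{F2} later conjectured a formula for the largest volume of a set with given $|A|$ and $|A+A|$. Beyond the ranges just mentioned, it has been verified for chains \cite{FS} and for unions of three intervals \cite{FSS}. Qualitative structure theorems for doubling up to about $4$ are given in \cite{EGM,JM}.

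Our main result gives the exact bounds for all $|A+A|\le 4k-8$.

\begin{thm}\label{main}
Let $A\subseteq\Z$ satisfy $|A|=k$ and $|A+A|=3k-3+r$, where $0\le r\le k-5$. Then at least one of the following holds.

{\rm(a)} $A$ is contained in an arithmetic progression with at most $2k-1+2r$ terms.

{\rm(b)} There are a convex lattice polygon $C$ with $|C\cap\Z^2|\le k+r$, and an affine map $\psi:\Z^2\to\Z$ that is a Freiman isomorphism on $C\cap\Z^2$, such that $A\subseteq\psi(C\cap\Z^2)$.
\end{thm}

Combining this with Theorem \ref{thmB} gives the following, whose case $s=3$ is the $3k-3+b$ conjecture for all $k\ge11$.

\begin{cor}\label{cor}
Let $s\ge3$ be an integer, and let $A\subseteq\Z$ satisfy $|A|=k\ge2s^2-3s+2$ and
$$3k-3\le|A+A|=3k-3+r<\left(4-\tfrac2s\right)k-2s+1.$$
Then $A$ is contained either in an arithmetic progression with at most $2k-1+2r$ terms, or in a union of at most $s-1$ arithmetic progressions with a common difference and at most $k+r$ terms in total. For $s=3$, this union is a bi-arithmetic progression.
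\end{cor}

The following examples (see \cite{FS,FSS}) show that Theorem \ref{main} is best possible. For $0\le i\le j-3$, let $A_{j,i}=\{0\}\cup\{i+1,\ldots,i+j-1\}$. This set is one-dimensional, has $j$ elements, and has a sumset of size $2j-1+i$. If $A$ is one-dimensional with $\min A=0$, then adjoining $2\max A$ keeps it one-dimensional and adds $|A|$ elements to the sumset. Applying this operation once to $A_{k-1,r+1}$ gives equality in (a). Adjoining a very large integer to $A_{k-1,r}$ gives equality in (b). For $k\ge 6$, applying the operation twice to $A_{k-2,1}$ gives a one-dimensional set with $r=k-4$ and volume $4k-7>2k-1+2r$, so the range of $r$ cannot be enlarged.

There are also extremal sets of a quite different shape. For $j\ge3$, the projected triangle $A=\{x+2jy\mid x,y\ge0,\ x+y\le j\}$ is one-dimensional, with $k=\binom{j+2}2$, $r=\frac12j(j-3)$ and $\max A=2j^2=2k-2+2r$.

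The one-dimensional part of Theorem \ref{main} is the case $A=B$ of the next result, which takes over where Theorem \ref{thmA} ends.

\begin{thm}\label{distinct}
Let $A,B\subseteq\Z$ be finite, with $\min A=\min B=0$, $\max A\ge\max B$, $\gcd(A)=1$ and $\dim A=1$. Let $\delta=1$ if $A\subseteq B$, and let $\delta=0$ otherwise. If
$$|A+B|=|A|+2|B|-2-\delta+r\quad\text{with}\quad 0\le r\le\min\{|A|-5,\ |B|-3-\delta\},$$
then $\max A\le|A|+\max\{|A|-2,\ |B|-\delta\}+2r-1$.
\end{thm}

For equal summands the argument works in every dimension.

\begin{thm}\label{volume}
Let $A$ be a $d$-dimensional set with $k$ elements. If
$$|A+A|=(d+2)k-\binom{d+2}{2}+r\quad\text{with}\quad 0\le r\le k-d-4,$$
then $\vol(A)\le 2(k+r)-d$.
\end{thm}

This bound is attained for all $d$, $k$ and $r$, by iterated pyramids of height one over the extremal one-dimensional sets. For $d=1$ it is Freiman's formula. Freiman, Serra and Spiegel \cite[Conjecture 1]{FSS} proposed the value $2(k+r)-1$ for every $d$ in this range. Their value is therefore a valid upper bound, but exceeds the true maximum by $d-1$. Our method does not reach Freiman's formula for $|A+A|\ge4k-7$.

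The proofs rest on the interpretation of $|A+A|$ as a value of the Hilbert function of a toric variety, as in Khovanskii \cite{Kh}. Following Castelnuovo, we cut this variety by a generic linear space to obtain a finite set $\Gamma$. In Section 2 we show that, if $\Gamma$ is large and the sumset is small, then the quadrics through $\Gamma$ have a common tangent direction at a point of $\Gamma$. In Section 3 this direction yields a Freiman homomorphism that is not affine, which contradicts the definition of $\dim A$.

For equal summands, the result of Section 2 is a first order form of a conjecture of Eisenbud and Harris \cite{EH,EGH}. That conjecture says that, for $r\le n-3$, any set of at least $2n+2r+3$ points in uniform position in $\mathbb P^n$ that imposes $2n+1+r$ conditions on quadrics lies on a curve of degree at most $n+r$. The case $r=0$ is due to Castelnuovo, and the case $r=1$ to Fano and to Eisenbud and Harris. Petrakiev \cite{Pe} proved the cases $r=2,3$ for points in symmetric position, which is the hypothesis we use. See \cite{Ra} for an infinitesimal approach to the conjecture. Our use of extremal subspaces for a supermodular function is modelled on the arguments of Hamidoune \cite{Ham} and Petridis \cite{Pt}.

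We end the introduction with the standard results that we need. Parts (i) and (ii) below are in \cite{KL} and \cite{F1} respectively (see also \cite[Chapter 5]{TV}), and part (iii) is Blichfeldt's bound \cite{Bl}. Here $\mu_d$ is Lebesgue measure.

\begin{theirtheorem}\label{thmC}
Let $A\subseteq\Z^d$ be a finite set lying in no hyperplane, and suppose that $\dim A=d$.

{\rm(i)} Every Freiman homomorphism from $A$ to a field of characteristic zero is the restriction of an affine map.

{\rm(ii)} $|A+A|\ge(d+1)|A|-\binom{d+1}2$.

{\rm(iii)} $\conv(A)$ contains at most $d!\,\mu_d(\conv(A))+d$ lattice points.
\end{theirtheorem}

The next theorem collects classical facts about generic linear sections, applied to the projective toric variety of $A$. Part (i) is Kouchnirenko's theorem \cite{Ku} together with Bertini's theorem. Part (ii) is \cite[Proposition 18.10]{H}. Part (iii) is Harris' monodromy lemma \cite[Chapter III, \S1]{ACGH}, with the monodromy group identified with the Galois group as in \cite{H2}.

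\begin{theirtheorem}\label{thmD}
Let $A\subseteq\Z^d$ be a finite set such that $A-A$ generates $\Z^d$. Let $F_i=\sum_{a\in A}c_{i,a}z^a$ for $1\le i\le d$, where the $c_{i,a}$ are independent indeterminates over $\mathbb C$. Let $K$ be an algebraic closure of $K_0=\mathbb C(c_{i,a})$. For $0\le i\le d$, let $X_i\subseteq(K^\times)^d$ be the set of common zeros of $F_1,\ldots,F_i$, and put $\Gamma=X_d$.

{\rm(i)} $|\Gamma|=d!\,\mu_d(\conv(A))$, and the Jacobian of $F_1,\ldots,F_d$ is nonzero at each point of $\Gamma$.

{\rm(ii)} $X_i$ is irreducible for $i<d$. For every $i\le d$, a Laurent polynomial over $K$ with exponents in $A$ that vanishes on $X_i$ is a linear combination of $F_1,\ldots,F_i$.

{\rm(iii)} The Galois group of $K/K_0$ induces every permutation of $\Gamma$.
\end{theirtheorem}

\section{Lower Bound Estimates for Products of Subspaces}

\subsection{Symmetric Sets of Points}

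Throughout this section, $K$ is an infinite field and $\Gamma$ is a finite set. A group $G$ acts on $K$ by field automorphisms and acts on $\Gamma$, inducing every permutation of $\Gamma$. It then acts semilinearly on the algebra $K^\Gamma$ by $(\sigma x)(\sigma P)=\sigma(x(P))$. For subspaces $U,V\subseteq K^\Gamma$, we write $UV$ for the span of the pointwise products $xv$ with $x\in U$ and $v\in V$.

Let $X\subseteq K^\Gamma$ be a $G$-invariant subspace. The rank of the restriction map $X\to K^S$ depends only on $|S|$. Since this map is bijective for some $S\subseteq\Gamma$, it follows that
\begin{equation}\label{mds}
\operatorname{rank}(X\to K^S)=\min\{|S|,\dim X\}\quad\text{for every }S\subseteq\Gamma.
\end{equation}

A \emph{tangent form} for $U$ at $P\in\Gamma$ is a linear map $\partial:U\to K$, not a multiple of evaluation at $P$, such that
\begin{equation}\label{tangent}
\sum_i\big(x_i(P)\,\partial y_i+y_i(P)\,\partial x_i\big)=0\quad\text{whenever } x_i,y_i\in U\text{ and }\sum_ix_iy_i=0.
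\end{equation}
The aim of this section is the following theorem.

\begin{thm}\label{points}
Let $U,V\subseteq K^\Gamma$ be $G$-invariant subspaces of dimensions $n+1$ and $m$, and let $0\le r\le\min\{n,m\}-3$. If
$$\dim UV\le n+m+r\quad\text{and}\quad|\Gamma|\ge n+\max\{n,m\}+2r+2,$$
then $U$ has a tangent form at some point of $\Gamma$.
\end{thm}

We prove it by induction, and the induction needs a more flexible setting. A \emph{system} consists of the following data, where all vector spaces are finite dimensional over $K$:
\begin{itemize}
\item a finite set $E$, a vector space $N$, and vectors $\nu_P\in N$ for $P\in E$;
\item a subspace $\Lambda\subseteq N^E$ containing, for each $P\in E$, the vector $\hat\nu_P$ that has entry $\nu_P$ at $P$ and is zero elsewhere;
\item a vector space $\B$, with linear maps $\beta\mapsto\beta_{PQ}\in N$ and $\beta\mapsto f_P(\beta)\in K$ for $P,Q\in E$;
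\item a vector space $I$, with linear forms $\kappa_P$ for $P\in E$, and linear forms $q\mapsto q_{PQ}=q_{QP}$ for $P\ne Q$.
\end{itemize}
These are required to satisfy four conditions.
\begin{itemize}
\item[(S1)] We have $\beta_{PQ}=\beta_{QP}$. If $f_P(\beta)=0$, then the row $(\beta_{PQ})_{Q\in E}$ lies in $\Lambda$.
\item[(S2)] For all $q\in I$ and $\beta\in\B$,
$$\sum_{\{P,Q\}}q_{PQ}\,\beta_{PQ}=\sum_{P}\kappa_P(q)f_P(\beta)\,\nu_P,$$
where the first sum is over unordered pairs of distinct elements of $E$.
\item[(S3)] For each $P$, the form $\kappa_P$ is not a linear combination of the forms $q_{PQ}$, $Q\ne P$.
\item[(S4)] Some group acts on $K$ by automorphisms, on $N$ and $\B$ semilinearly, and on $E$ inducing every permutation. It preserves $\Lambda$, and the $\nu_P$, $\beta_{PQ}$ and $f_P$ are equivariant.
\end{itemize}
Arguments ``by symmetry'' will refer to (S4).

Given a system, let $\Delta$ be the span of the $\hat\nu_P$, and put
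$$n=|E|,\qquad g=\dim\Lambda/\Delta,\qquad s=\dim\operatorname{span}\{\nu_P\},\qquad t=\dim\operatorname{span}\{f_P\}.$$
We call the system \emph{admissible} if the three numbers
$$x=t-g-2,\qquad y=s-g-2,\qquad z=s+t-n-g-1$$
are all nonnegative.

Let $L_P=\{\phi_P\mid\phi\in\Lambda\}\subseteq N$ be the space of $P$-th entries of $\Lambda$. For a subspace $L\subseteq N$, let
$$\Lambda(L)=\Lambda\cap L^E,\qquad\ep(L)=\dim\Lambda(L)-\dim L.$$
Since $\Lambda(L\cap L')=\Lambda(L)\cap\Lambda(L')$ and $\Lambda(L+L')\supseteq\Lambda(L)+\Lambda(L')$, we have
\begin{equation}\label{super}
\ep(L+L')+\ep(L\cap L')\ge\ep(L)+\ep(L').
\end{equation}
By symmetry, $\dim L_P$ and $\ep(L_P)$ do not depend on $P$.

\begin{lem}\label{key}
There is no admissible system satisfying any one of the following conditions:
$$\text{\rm(a) } y\ge1\text{ and }z\ge1;\qquad\text{\rm(b) }\ep(L_P)\ge1;\qquad\text{\rm(c) } g=0.$$
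\end{lem}

Before proving the lemma, we deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{points}]
Suppose that $U$ has no tangent form. We construct an admissible system satisfying (a).

Choose $E\subseteq\Gamma$ with $|E|=n$, and a point $O\in\Gamma\setminus E$. By (\ref{mds}), $U$ has a basis consisting of $u$ and $e_P$ $(P\in E)$, dual to the evaluations at $O$ and at the points $P\in E$. Also by (\ref{mds}), $u$ vanishes only on $E$. Since $|\Gamma\setminus E|\ge m$, multiplication by $u$ is injective on $V$.

Let $N$ be the dual space of $V$, and let $\nu_P$ be evaluation at $P$. To a linear form $\phi$ on $UV$ that vanishes on $uV$, associate the vector in $N^E$ whose $P$-th entry is $v\mapsto\phi(e_Pv)$. Let $\Lambda$ be the set of these vectors. Evaluation at $P$ gives $\hat\nu_P$. As $UV=uV+\sum_Pe_PV$, we have $\dim\Lambda=\dim UV-m\le n+r$.

Let $\B$ be the space of all $w\in K^\Gamma$ whose product with every element of $UV$ has sum zero over $\Gamma$. For $w\in\B$, define $f_P(w)=w(P)$, and define $w_{PQ}\in N$ by
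$$w_{PQ}(v)=\sum_{\Gamma\setminus E}\frac{w\,e_Pe_Q\,v}{u}.$$
From the definition of $\B$,
\begin{equation}\label{residue}
\sum_{\Gamma\setminus E}w\,h\,v=-\sum_{P\in E}w(P)h(P)v(P)\qquad(h\in U,\ v\in V).
\end{equation}
If $w(P)=0$, then (\ref{residue}) with $h=e_P$ shows that the linear form $\zeta\mapsto\sum_{\Gamma\setminus E}we_P\zeta/u$ on $UV$ vanishes on $uV$. The associated element of $\Lambda$ is $(w_{PQ})_{Q\in E}$. Thus (S1) holds.

Let $I$ be the space of quadratic forms in $u$ and the $e_P$ that vanish on $\Gamma$. Such a form has no term $e_P^2$, since it vanishes at $P$. It can therefore be written uniquely as
$$q=\sum_{\{P,Q\}}q_{PQ}\,e_Pe_Q+u\,h_q,\qquad h_q\in U.$$
Put $\kappa_P(q)=h_q(P)$. As $q$ vanishes on $\Gamma$, we have $\sum q_{PQ}w_{PQ}(v)=-\sum_{\Gamma\setminus E}wh_qv$, so (S2) follows from (\ref{residue}).

If (S3) fails at $P$, then there are scalars $\tau_Q$ with $\kappa_P(q)+\sum_{Q\ne P}\tau_Qq_{PQ}=0$ for all $q\in I$. Define $\partial u=1$, $\partial e_P=0$ and $\partial e_Q=\tau_Q$ for $Q\neq P$. The last equation says that every $q\in I$ has derivative zero at $P$ in the direction $\partial$, which is (\ref{tangent}). Since $\partial u\ne0=u(P)$, this makes $\partial$ a tangent form, contrary to assumption. So (S3) holds. Condition (S4) holds for the subgroup of $G$ that fixes $O$ and preserves $E$, since this subgroup fixes $u$ and permutes the $e_P$.

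It remains to estimate the parameters. By (\ref{mds}), $s=\min\{n,m\}\ge r+3$. In particular the $\nu_P$ are nonzero, so $g=\dim\Lambda-n\le r$, and hence $y\ge1$. Moreover,
$$\dim\B=|\Gamma|-\dim UV\ge\max\{n,m\}-m+r+2\ge n-s+g+2.$$
The right hand side is at most $n$, and $\B$ is $G$-invariant, so (\ref{mds}) gives $t\ge n-s+g+2$. Thus $z\ge1$ and, since $s\le n$, also $x\ge0$. This contradicts Lemma \ref{key}.
\end{proof}

\subsection{Reduction of Systems}

\begin{proof}[Proof of Lemma \ref{key}]
Suppose the lemma is false, and take a counterexample with $g$ minimum. Since $n\ge s\ge2$, all the $\nu_P$ are nonzero by symmetry, so $\dim\Lambda=n+g$. Let $\ell$ be the common dimension of the spaces $L_P$. The projection $\Lambda\to L_P$ maps $\Delta$ onto $K\nu_P$, whence
\begin{equation}\label{ell}
\ell\le g+1.
\end{equation}

\begin{claim}\label{c1}
If $P\ne R$, then $\nu_P\notin L_R$.
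\end{claim}

\begin{proof}
Otherwise, by symmetry, $L_R$ contains every $\nu_Q$. Then (\ref{ell}) gives $s\le g+1$, contradicting $y\ge0$.
\end{proof}

\begin{claim}\label{c2}
If $P\ne R$, then there is a scalar $\tau_{PR}$ such that $\beta_{PR}-\tau_{PR}f_P(\beta)\nu_P\in L_R$ for all $\beta\in\B$.
\end{claim}

\begin{proof}
By (S1), we have $\beta_{PR}\in L_R$ whenever $f_P(\beta)=0$. Hence there is a vector $o_P\in N$ with $\beta_{PR}\equiv f_P(\beta)o_P\pmod{L_R}$ for all $\beta$. If the claim fails for one $P\ne R$, then by symmetry it fails for all of them, so that $o_P\notin K\nu_P+L_R$ for all $P\ne R$.

Consider those $\beta$ for which $f_R(\beta)=0$ and the row $(\beta_{RQ})_{Q\in E}$ lies in $\Delta$. By (S1), they form a subspace of codimension at most $g+1$ in $\B$. For such $\beta$ and $P\neq R$ we have $\beta_{PR}\in K\nu_P$, which forces $f_P(\beta)=0$. So every $f_P$ vanishes on this subspace, and $t\le g+1$. This contradicts $x\ge0$.
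\end{proof}

\begin{claim}\label{c3}
We have $g\ge1$ and $\ell\ge2$.
\end{claim}

\begin{proof}
If $\ell=1$, then $\Lambda=\Delta$ and $g=0$. So it suffices to rule out $g=0$. In that case $L_R=K\nu_R$ for every $R$, and by Claim \ref{c1} the vectors $\nu_P$ and $\nu_R$ are independent for $P\ne R$. Applying Claim \ref{c2} to both $(P,R)$ and $(R,P)$ gives
$$\beta_{PR}=\tau_{PR}f_P(\beta)\nu_P+\tau_{RP}f_R(\beta)\nu_R.$$
Substituting into (S2), we obtain
$$\sum_P\kappa_P'(q)f_P(\beta)\nu_P=0,\qquad\text{where }\kappa'_P(q)=\kappa_P(q)-\sum_{R\ne P}\tau_{PR}\,q_{PR}.$$
Each $\kappa'_P$ is nonzero by (S3), and $K$ is infinite, so we can fix $q$ with $\kappa'_P(q)\ne0$ for all $P$. The vectors $(\kappa'_P(q)f_P(\beta))_{P\in E}$ then form a $t$-dimensional space of linear relations among the $\nu_P$. Hence $t\le n-s$, contradicting $z\ge0$.
\end{proof}

In view of Claim \ref{c3}, our system satisfies (a) or (b). Fix $R\in E$. By (\ref{super}), the subspaces of $L_R$ on which $\ep$ is largest are closed under sums and intersections. Let $L$ be the largest of them. It is invariant under the stabilizer of $R$. It also contains $\nu_R$, since otherwise adjoining $\nu_R$ would add $\hat\nu_R$ to $\Lambda(L)$ and so would not decrease $\ep$. Put
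$$\lambda=\dim L,\qquad\ep_1=\ep(L),\qquad\ep_0=\ep(L_R).$$
Then $1\le\lambda\le\ell$ and $\ep_1\ge\max\{0,\ep_0\}$.

We now delete $R$ to form a smaller system. Let $E'=E\setminus\{R\}$ and $N'=N/L$. Let $\Lambda'$ be the image in $(N')^{E'}$ of $\Lambda_0=\{\phi\in\Lambda\mid\phi_R\in L\}$. Let
$$\B'=\{\beta\in\B\mid f_R(\beta)=0,\text{ and }\beta_{PR}\in L+K\nu_P\text{ for all }P\in E'\}.$$
By Claims \ref{c1} and \ref{c2}, every $\beta\in\B'$ satisfies
\begin{equation}\label{cong}
\beta_{PR}\equiv\tau_{PR}f_P(\beta)\nu_P\pmod L\qquad(P\in E').
\end{equation}
For $P,Q\in E'$, we reduce $\nu_P$ and $\beta_{PQ}$ modulo $L$, keep $f_P$, $I$ and $q_{PQ}$, and replace $\kappa_P(q)$ by $\kappa_P(q)-\tau_{PR}\,q_{PR}$.

\begin{claim}\label{c4}
These data form a system. Its parameters satisfy $g'<g$ and
\begin{equation}\label{change}
x'\ge x+(\lambda-2)+2\ep_1-\ep_0,\qquad y'\ge y+(\ell-\lambda-1)+\ep_1,\qquad z'\ge z-1+2\ep_1-\ep_0.
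\end{equation}
\end{claim}

\begin{proof}
If $\beta\in\B'$ and $f_P(\beta)=0$, then the row $(\beta_{PQ})_{Q\in E}$ lies in $\Lambda_0$ by (\ref{cong}). This gives (S1). Reducing (S2) modulo $L$, and using (\ref{cong}) and $f_R(\beta)=0$, gives (S2) for the new data. Condition (S3) is inherited, and (S4) holds for the stabilizer of $R$.

The space $\Lambda_0$ has codimension $\ell-\lambda$ in $\Lambda$, and the kernel of $\Lambda_0\to\Lambda'$ is $\Lambda(L)$, of dimension $\lambda+\ep_1$. Hence $\dim\Lambda'=n+g-\ell-\ep_1$. By Claim \ref{c1}, the $n-1$ vectors $\nu_P$ with $P\in E'$ remain nonzero in $N'$. Therefore
$$g'=g+1-\ell-\ep_1<g.$$
Since $\nu_R\in L$, we also have
$$s'\ge s-\lambda.$$
Finally, suppose $f_R(\beta)=0$. By (S1) and Claim \ref{c2}, the vector
$$(\beta_{RQ})_{Q\in E}-\sum_{P\in E'}\tau_{PR}f_P(\beta)\hat\nu_P$$
lies in $\Lambda(L_R)$, and if it lies in $\Lambda(L)$ then $\beta\in\B'$. So $\B'$ has codimension at most $1+\dim\Lambda(L_R)-\dim\Lambda(L)$ in $\B$. As $f_R$ vanishes on $\B'$, it follows that
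$$t'\ge t-1-(\ell+\ep_0)+(\lambda+\ep_1).$$
Together with $n'=n-1$, these estimates give (\ref{change}).
\end{proof}

There are three cases.

\medskip
\textbf{Case A:} $L\ne L_R$. Then $\lambda\le\ell-1$ and, since $L$ is the largest maximizer, $\ep_0\le\ep_1-1$. Thus (\ref{change}) gives
$$x'\ge x+\ep_1,\qquad y'\ge y+\ep_1,\qquad z'\ge z+\ep_1.$$
If our system satisfies (b), then $\ep_1\ge1$. So under either (a) or (b), the new system is admissible and satisfies (a). This contradicts the minimality of $g$.

\medskip
\textbf{Case B:} $L=L_R$, and $\ep(L_P\cap L_R)<\ep_0$ for some $P\ne R$. Here $\lambda=\ell\ge2$ and $\ep_1=\ep_0\ge0$, so (\ref{change}) gives
$$x'\ge x,\qquad y'\ge y-1+\ep_0,\qquad z'\ge z-1+\ep_0.$$
Under either (a) or (b), the new system is therefore admissible. Since $\Lambda_0=\Lambda$, its space of $P$-th entries is $L'_P=(L_P+L_R)/L_R$, and $\Lambda'(L'_P)\cong\Lambda(L_P+L_R)/\Lambda(L_R)$. Hence, by (\ref{super}),
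$$\ep'(L'_P)=\ep(L_P+L_R)-\ep(L_R)\ge\ep(L_P)-\ep(L_P\cap L_R)\ge1.$$
So the new system satisfies (b), again contradicting the minimality of $g$.

\medskip
\textbf{Case C:} $L=L_R$, and $\ep(L_P\cap L_R)=\ep_0$ for all $P$. For nonempty $S\subseteq E$, write $L_S=\bigcap_{P\in S}L_P$. The maximizers of $\ep$ in $L_R$ are closed under intersection, so $\ep(L_S)=\ep_0$ whenever $R\in S$. By symmetry,
\begin{equation}\label{tight}
\ep(L_S)=\ep_0\ge0\quad\text{for all nonempty }S\subseteq E.
\end{equation}

\textbf{Subcase C.1:} $L_E\ne0$. The subspace $L_E$ is invariant under the whole group. We obtain a system by reducing $N$ and $\Lambda$ modulo $L_E$, keeping $E$, $\B$ and $I$. By Claim \ref{c1}, no $\nu_P$ lies in $L_E$. The parameters of this system therefore satisfy
$$g'=g-\dim L_E-\ep_0<g,\qquad s'\ge s-\dim L_E,\qquad t'=t,\qquad n'=n.$$
So each of $x$, $y$ and $z$ increases by at least $\ep_0$. Under either (a) or (b), this system is admissible and satisfies (a), a contradiction.

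\medskip
\textbf{Subcase C.2:} $L_E=0$. Then $\ep_0=0$ by (\ref{tight}), so our system satisfies (a). In particular,
\begin{equation}\label{nbig}
n\ge s\ge g+3.
\end{equation}
Let $j$ be the largest size of a set $S$ with $L_S\ne0$, so that $1\le j\le n-1$. By symmetry and (\ref{tight}), $\Lambda(L_S)\ne0$ for every $S$ of size $j$. Each $\phi\in\Lambda(L_S)$ vanishes outside $S$, because $\phi_Q\in L_S\cap L_Q=0$ for $Q\notin S$. By symmetry, for each $Q\in S$ some $\phi\in\Lambda(L_S)$ has $\phi_Q\ne0$.

If $j=1$, then the $n$ spaces $\Lambda(L_P)$ have disjoint supports, and each has dimension $\ell\ge2$. Hence $n+g\ge2n$, contradicting (\ref{nbig}).

So $j\ge2$. Fix $S_0\subseteq E$ with $R\in S_0$ and $|S_0|=j+1$. The $j$ subspaces $L_{S_0\setminus\{P\}}$, for $P\in S_0\setminus\{R\}$, are linearly independent. Indeed, all of them except $L_{S_0\setminus\{P\}}$ lie in $L_P$, while $L_{S_0\setminus\{P\}}\cap L_P=L_{S_0}=0$. Choosing a nonzero element of each $\Lambda(L_{S_0\setminus\{P\}})$, we obtain $j$ independent elements of $\Lambda(L_R)$, all supported in $S_0$.

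Next, for each $Q\notin S_0$, choose $S$ of size $j$ with $\{R,Q\}\subseteq S\subseteq S_0\cup\{Q\}$. Then $\Lambda(L_S)\subseteq\Lambda(L_R)$ contains an element supported in $S_0\cup\{Q\}$ with nonzero entry at $Q$. This gives $n-j-1$ further independent elements. Consequently
$$\ell=\dim\Lambda(L_R)\ge n-1.$$
This contradicts (\ref{ell}) and (\ref{nbig}), and the lemma is proved.
\end{proof}

\section{Sets with Small Sumset}

Let $A$ be a set of dimension $d\ge1$ with $k$ elements. Replacing $A$ by a Freiman isomorphic copy, we may assume that $A\subseteq\Z^d$ and that $A-A$ generates $\Z^d$. Let $F_i$, $X_i$, $K$ and $\Gamma$ be as in Theorem \ref{thmD}, and let $G$ be the Galois group of $K/K_0$. By Theorem \ref{thmD}(iii), we are in the setting of Section 2.

For a finite set $B\subseteq\Z^d$, let $K[B]$ be the space of Laurent polynomials with exponents in $B$. Let $U_B\subseteq K^\Gamma$ be its image under restriction to $\Gamma$. The restriction of each monomial is fixed by $G$, so $U_B$ is $G$-invariant. Also $U_AU_B=U_{A+B}$. By Theorem \ref{thmD}(ii),
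$$\dim U_A=n+1,\qquad\text{where }n=k-d-1.$$

\begin{lem}\label{notangent}
The space $U_A$ has no tangent form.
\end{lem}

\begin{proof}
Suppose $\partial$ is a tangent form at $P$, and put $\chi(a)=\partial(z^a)/z^a(P)$ for $a\in A$. If $a_1+a_2=a_3+a_4$, then applying (\ref{tangent}) to $z^{a_1}z^{a_2}-z^{a_3}z^{a_4}=0$ gives $\chi(a_1)+\chi(a_2)=\chi(a_3)+\chi(a_4)$. So $\chi$ is a Freiman homomorphism. By Theorem \ref{thmC}(i), we have $\chi(a)=\xi_0+\sum_{j=1}^d\xi_ja^{(j)}$ for some $\xi_0,\ldots,\xi_d\in K$, where $a^{(j)}$ is the $j$-th coordinate of $a$.

Each $F_i$ restricts to zero on $\Gamma$. Hence
$$0=\sum_{a\in A}c_{i,a}z^a(P)\chi(a)=\sum_{j=1}^d\xi_j\Big(z_j\frac{\partial F_i}{\partial z_j}\Big)(P)\qquad(1\le i\le d).$$
By Theorem \ref{thmD}(i), this forces $\xi_1=\cdots=\xi_d=0$. Thus $\partial$ is $\xi_0$ times evaluation at $P$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distinct}]
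Here $d=1$, $n=|A|-2$, and $\Gamma$ is the set of the $\max A$ distinct roots of $F_1$. Since $\max B\le\max A$, an element of $K[B]$ that vanishes on $\Gamma$ is a constant multiple of $F_1$. As $F_1\in K[B]$ exactly when $A\subseteq B$, we have $m:=\dim U_B=|B|-\delta$.

The subspace $F_1K[B]$ of $K[A+B]$ vanishes on $\Gamma$, so
$$\dim U_AU_B\le|A+B|-|B|=n+m+r.$$
By hypothesis, $0\le r\le\min\{n,m\}-3$. Theorem \ref{points} and Lemma \ref{notangent} now give $\max A=|\Gamma|\le n+\max\{n,m\}+2r+1$, which is the required bound.
\end{proof}

We return to arbitrary $d$. Part (i) of the next lemma is Castelnuovo's classical argument, and part (ii) is where Section 2 is needed.

\begin{lem}\label{degree}
Let $\mu=d!\,\mu_d(\conv(A))$.

{\rm(i)} If $|A+A|=(d+1)k-\binom{d+1}2+r$ with $0\le r\le k-d-2$, then $\mu\le k-d+r$.

{\rm(ii)} If $|A+A|=(d+2)k-\binom{d+2}2+r$ with $0\le r\le k-d-4$, then $\mu\le2(k-d+r)$.
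\end{lem}

\begin{proof}
Recall that $\mu=|\Gamma|$. Let $1\le i\le d$, and suppose that $h\in K[A]$ satisfies $F_ih\in\sum_{j<i}F_jK[A]$. By Theorem \ref{thmD}(ii), $X_{i-1}$ is irreducible and $F_i$ does not vanish identically on it. So $h$ vanishes on $X_{i-1}$, and is therefore a linear combination of $F_1,\ldots,F_{i-1}$. It follows that $\sum_{i=1}^dF_iK[A]$ has dimension at least $\sum_{i=1}^d(k-i+1)=dk-\binom d2$. This subspace of $K[A+A]$ vanishes on $\Gamma$, whence
\begin{equation}\label{section}
\dim U_AU_A\le|A+A|-dk+\binom d2.
\end{equation}

In case (i), (\ref{section}) gives $\dim U_AU_A\le n+1+r\le2n$. Consider any set of at most $2n+1$ points of $\Gamma$, and one point $P$ of this set. By (\ref{mds}), there is a product of two elements of $U_A$ that vanishes at the other points of the set but not at $P$. Hence $\dim U_AU_A\ge\min\{\mu,2n+1\}$, and so $\mu\le n+1+r=k-d+r$.

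In case (ii), (\ref{section}) gives $\dim U_AU_A\le2n+1+r$, and we have $r\le n-3$. Theorem \ref{points}, with $U=V=U_A$ and $m=n+1$, together with Lemma \ref{notangent}, gives $\mu\le2n+2r+2=2(k-d+r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
By Lemma \ref{degree}(ii) and Theorem \ref{thmC}(iii), we have $\vol(A)\le2(k-d+r)+d=2(k+r)-d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $|A+A|\le4k-8$, Theorem \ref{thmC}(ii) shows that $\dim A\le2$. If $\dim A=1$, then after a translation and a dilation we may apply Theorem \ref{distinct} with $B=A$, and (a) follows.

Suppose $\dim A=2$. Let $A'\subseteq\Z^2$ be Freiman isomorphic to $A$, with $A'-A'$ generating $\Z^2$. By Theorem \ref{thmC}(i), the isomorphism $A'\to A$ extends to an affine map $\psi:\Z^2\to\Z$. Let $C=\conv(A')$. Lemma \ref{degree}(i) and Theorem \ref{thmC}(iii) give
$$2\mu_2(C)\le k-2+r\qquad\text{and}\qquad|C\cap\Z^2|\le k+r.$$
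If $\psi$ is a Freiman isomorphism on $C\cap\Z^2$, then (b) holds.

Otherwise, the linear part of $\psi$ vanishes on a nonzero lattice vector $v$ with $v/2\in C-C$. Dividing $v$ by a positive integer, we may take it to be primitive. Then $\psi(p)=c_0+c_1\det(v,p)$ for some integers $c_0$ and $c_1$. The area of $C$ is at least half the length of any chord multiplied by the width of $C$ perpendicular to that chord. Hence $|\det(v/2,\,p-p')|\le2\mu_2(C)$ for all $p,p'\in C$. So $A$ lies in an arithmetic progression with at most $4\mu_2(C)+1\le2k-3+2r$ terms, and (a) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The hypotheses give $2k/s\ge7$, so $|A+A|<4k-12$ and Theorem \ref{main} applies. We may assume that (b) holds. The preimage $A'$ of $A$ in $C\cap\Z^2$ satisfies $|A'+A'|=|A+A|$. By Theorem \ref{thmB}, it is covered by $s-1$ parallel lines, and one of these contains two points of $A'$.

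The lattice points of $C$ on these lines form arithmetic progressions with a common difference and at most $k+r$ terms in total. Their images under $\psi$ cover $A$. When $s=3$, the three sumsets formed from the two progressions lie on distinct parallel lines. Their images are pairwise disjoint, because $\psi$ is a Freiman isomorphism on $C\cap\Z^2$.
\end{proof}

\end{document}
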